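\documentclass[11pt]{article}
\usepackage{times,indentfirst,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\E}{{\bf E}}
\newcommand{\Prob}{{\bf P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\Large\bf EXACT SUBDIFFUSION IN THE LOCALIZED\\[1mm]
ANDERSON MODEL WITH POWER-LAW HOPPING}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the Anderson model on $\Z^d$, $d\ge1$, with hopping of order $|x|^{-\alpha}$, $\alpha>d$, at strong disorder, where the spectrum is pure point. For $\alpha-d<p<2\alpha-d$, we prove that the disorder-averaged $p$th moment of the position satisfies
$$
M_p(t)\sim C_p\,t^{(p+d-\alpha)/\alpha}\quad\mbox{as }t\to\infty,
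$$
and we identify the constant $C_p>0$.

In particular, for the fractional Anderson model $(-\Delta)^\sigma+V$ with $d+4\sigma>2$, the mean square displacement grows as $t^{(2-2\sigma)/(d+2\sigma)}$, however strong the disorder is, while the d.c.\ conductivity vanishes.

The main tool is a bound of optimal order for the second moment of the Green function, uniform in both the distance and the spectral parameter.

{\it AMS 2020 subject classifications}: Primary 82B44; secondary 47B80, 60H25

{\it Key words and phrases}: Fractional Anderson model; Long-range hopping; Anomalous transport; Green function; One big jump
\end{abstract}

\section{Introduction}

Let $V_x$, $x\in\Z^d$, be independent random variables with a common density $\rho$. We assume that $\rho$ is bounded, vanishes outside a bounded interval and is continuous almost everywhere, as the uniform density is. Let $J$ be a real even function on $\Z^d$ such that $J(0)=0$ and
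\begin{equation}\label{J}
J(x)=|x|^{-\alpha}\bigl(g(x/|x|)+o(1)\bigr)\quad\mbox{as }|x|\to\infty.
\end{equation}
Here $\alpha>d$, and $g\not\equiv0$ is a continuous function on the unit sphere $\mathbb S$; it may change sign. Consider the operator
$$
(H\psi)(x)=\sum_yJ(x-y)\psi(y)+V_x\psi(x)
$$
on $\ell^2(\Z^d)$, and its Green function $G(x,y;z)=(H-z)^{-1}(x,y)$. The main example is the {\it fractional Anderson model} $(-\Delta)^\sigma+V$, $0<\sigma<1$. Up to an additive constant it has this form, with $\alpha=d+2\sigma$ and $g$ a negative constant \cite[Theorem 2.2]{GR}.

We are interested in the transition probabilities and their moments,
$$
P_t(x)=\E|e^{-itH}(x,0)|^2,\qquad M_p(t)=\sum_x|x|^pP_t(x),\quad p>0.
$$
By the ergodic theorem, $M_p(t)$ is also the $p$th moment of the displacement in a single typical potential, averaged over the starting site. A bar denotes the Abel mean in time, $\overline f_t=\frac2t\int_0^\infty e^{-2u/t}f_u\,du$.

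The disorder is assumed to be strong in the following sense. For $s\in(d/\alpha,1)$, put $c_s=(2\|\rho\|_\infty)^s/(1-s)$ and $b(x)=c_s|J(x)|^s$. Let $b_n(x)$ be the sum of $\prod_jb(x_j-x_{j-1})$ over all self-avoiding paths $0=x_0,\ldots,x_n=x$. Throughout the paper we suppose that, for some such $s$,
\begin{equation}\label{strong}
\sum_{n\ge0}\sum_xb_n(x)<\infty.
\end{equation}
This holds if $\sum_xb(x)<1$. Hence it holds for the potential $\lambda V$ whenever $\lambda$ is large.

Anderson \cite{And} argued that there is no diffusion for hopping of this kind at strong disorder, and Aizenman and Molchanov \cite{AM} proved that the spectrum is pure point. Disertori, Maturana Escobar and Rojas-Molina \cite{DMR} studied the fractional model in the regime (\ref{strong}) and showed that $M_p$ is bounded for $p<\alpha s-d$. They pointed out that their estimates never reach $p=2$, and so do not decide whether the d.c.\ conductivity vanishes. They also expected dynamical localization to fail. Thus the question is: how does the particle move once the moments are no longer bounded?

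To state the answer we need some notation. Fix a real $E$. As shown in Section \ref{local}, almost surely there is a unique $u\in\ell^2$ such that $u(0)=1$ and $(H-E)u=0$ outside the origin. It is real and summable, and it does not depend on $V_0$. Put
$$
a=E-\sum_yJ(y)u(y),\qquad
\zeta=\frac{|\sum_yu(y)|}{\|u\|_2},\qquad
N_q(E)=\E\,\rho(a)\zeta^q.
$$
So $a$ is the value of $V_0$ that makes $u$ an eigenfunction. One may think of $N_q$ as the density of states in which a normalized eigenfunction $\psi$ has weight $|\sum_y\psi(y)|^q$. Finally, put
$$
A_q=\int_{\mathbb S}|g(\theta)|^qd\theta\int_\R N_q(E)^2dE,
$$
where $d\theta$ is the surface measure (the counting measure if $d=1$).

\begin{Theorem}\label{th.moments}
Let $p>0$ and $q=(p+d)/\alpha$. Then $0<A_q<\infty$.

{\rm(i)} If $1<q<2$, then
$$
M_p(t)\sim\frac{\pi\,\Gamma(1-q/2)}{\alpha(q-1)\Gamma(q/2)}\,A_q\,t^{q-1}
\quad\mbox{as }t\to\infty.
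$$

{\rm(ii)} If $q=1$, then $\overline M_p(t)\sim(\pi A_1/\alpha)\log t$ as $t\to\infty$.
\end{Theorem}

No averaging in time is needed in (i). There is no growth law outside the range $1\le q<2$: the proof also shows that $M_p$ is bounded if $q<1$, and that $\overline M_p(t)=\infty$ for large $t$ if $q\ge2$. The choice $p=2$ gives the following.

\begin{Corollary}
For the fractional Anderson model with $d+4\sigma>2$, there is a constant $D\in(0,\infty)$ such that
$$
M_2(t)\sim D\,t^{(2-2\sigma)/(d+2\sigma)}\quad\mbox{as }t\to\infty.
$$
\end{Corollary}

The condition $d+4\sigma>2$ excludes only $d=1$, $\sigma\le1/4$, where $\overline M_2$ is infinite for large times. The exponent lies in $(0,1)$ and does not depend on the disorder. We stress that these results concern averaged moments at strong disorder. We do not treat weak disorder, nor the growth for one fixed potential and starting site.

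Theorem \ref{th.moments} rests on two results about the Green function. Put
$$
h(\kappa)=\frac{\kappa^2}{\sqrt{1+\kappa^2}},
$$
which is of order $\min(\kappa,\kappa^2)$.

\begin{Theorem}\label{th.bound}
There exists $C$ such that
$$
\E|G(0,x;E+i\eta)|^2\le C\,h(|x|^{-\alpha}/\eta)
\quad\mbox{for all }x\ne0,\ E\in\R\mbox{ and }\eta>0.
$$
\end{Theorem}

For comparison, the fractional moment estimate of \cite{DMR} and the inequality $|G|\le1/\eta$ give $C\eta^{s-2}|x|^{-\alpha s}$. That bound is not summable against $|x|^p$ for any $p$ in Theorem \ref{th.moments}. The next theorem shows that the order in Theorem \ref{th.bound} is exact.

\begin{Theorem}\label{th.local}
Let $(a',\zeta')$ be an independent copy of $(a,\zeta)$. For almost every $E$,
$$
\E|G(0,x;E+i\eta)|^2=\pi^2\,\E\,\rho(a)\rho(a')\,h\bigl(|J(x)|\zeta\zeta'/\eta\bigr)
+o\bigl(h(|x|^{-\alpha}/\eta)\bigr)
$$
as $|x|\to\infty$ and $\eta\downarrow0$, with no relation between $x$ and $\eta$.
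\end{Theorem}

The mechanism is that of a single big jump. Two localized states at distance $|x|$ are coupled by one long hop, of amplitude $|J(x)|\zeta\zeta'$. They are in resonance with probability of order $|J(x)|$, and they then exchange the particle in a time of order $1/|J(x)|$. This picture of resonant pairs is due to Mott \cite{Mott} and, for power-law hopping, to Levitov \cite{Lev}; see Kawa and Machnikowski \cite{KM} for a related non-rigorous study of wave packets. The difficulty is to control all other resonances in the second moment. We do so by proving that a suitably normalized coupling between $0$ and $x$ is $O(|x|^{-\alpha})$ in every $L^k$, although the Green function itself has only fractional moments uniformly in $\eta$.

Other rigorous work on power-law hopping concerns the spectral type, the decay of eigenfunctions and the boundedness of low moments. We mention Shi \cite{Shi}, Jian and Sun \cite{JS}, Aloisio {\it et al.} \cite{Alo}, and the recent papers of Jiang and Shi \cite{JiSh1,JiSh2}, the first of which covers every disorder in dimension one. Transport in spite of pure point spectrum is known for certain one-dimensional operators; see del Rio {\it et al.} \cite{RJLS}, Jitomirskaya {\it et al.} \cite{JSS}, and Nakano and Xia \cite{NX}. In the random examples it is caused by exceptional energies. Here all energies with $N_q(E)>0$ contribute, and the dimension is arbitrary. We know of no earlier determination of a positive transport exponent for the present model.

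In Section \ref{trunc} we estimate Green functions of truncated operators; this is the only place where (\ref{strong}) is used directly. In Section \ref{ell1} we compare the $\ell^1$ and $\ell^2$ norms of solutions. Theorems \ref{th.bound}, \ref{th.local} and \ref{th.moments} are proved in Sections \ref{hop}, \ref{local} and \ref{moments}. In Section \ref{cond} we answer the question about the conductivity. Below $z=E+i\eta$ with $\eta>0$, and the constants $C$ do not depend on $z$, on sites, or on sets of sites.

\section{Green functions of truncated operators}\label{trunc}

For $D\subset\Z^d$ and $1\le\ell\le\infty$, let $H^{D,\ell}$ be the restriction of $H$ to $\ell^2(D)$ with all hops longer than $\ell$ deleted. Put $G^{D,\ell}=(H^{D,\ell}-z)^{-1}$ and $G^D=G^{D,\infty}$. Part (i) of the next lemma is essentially in \cite{DMR}, which builds on \cite{AM,Sch}. Part (ii) uses the truncation argument of Fuk and Nagaev \cite{FN}.

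\begin{Lemma}\label{lm.frac}
{\rm(i)} $\E|G^{D,\ell}(x,y)|^s\le C(1+|x-y|)^{-\alpha s}$.

{\rm(ii)} There exists $m\ge1$ such that, for all finite $\ell$,
$$
\sum_{y:|y-x|\ge m\ell}\E|G^{D,\ell}(x,y)|^s\le C\ell^{-2\alpha s}.
$$
\end{Lemma}

\begin{proof}
We have $G^{D,\ell}(x,x)=1/(V_x-c)$, where $c$ does not depend on $V_x$, and $\int\rho(v)|v-c|^{-s}dv\le c_s$. For $y\ne x$,
$$
G^{D,\ell}(x,y)=-G^{D,\ell}(x,x)\sum_{w\in D\setminus\{x\},\,|w-x|\le\ell}
J(x-w)G^{D\setminus\{x\},\ell}(w,y).
$$
Take the $s$th power, integrate over $V_x$ and iterate. The remainder after $n$ steps is at most $\eta^{-s}\sum_wb_n(w)$, which tends to zero. Therefore
$$
\E|G^{D,\ell}(x,y)|^s\le c_s\sum_nb_n^\ell(y-x),
$$
where $b_n^\ell$ counts only the paths whose steps have length at most $\ell$.

By (\ref{strong}), there are $N\ge1$ and $\gamma\in(0,1)$ with $\sum_xb_N(x)\le\gamma$. For $0\le j<N$, we have $b^\ell_{kN+j}\le(b_N^\ell)^{*k}*b_j^\ell$. Each of these $k+1$ factors is $O((1+|x|)^{-\alpha s})$. When the convolution is evaluated at $x$, one of the arguments has length at least $|x|/(k+1)$. So the convolution is at most $C(k+1)^{1+\alpha s}\gamma^{k}(1+|x|)^{-\alpha s}$, and (i) follows.

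Take $\beta\in(0,\alpha s-d)$ and $\theta=\beta\log(N\ell)/(N\ell)$. Then $e^{\theta|x|}\le C(1+|x|)^\beta$ for $|x|\le N\ell$. By dominated convergence, $\sum_xb_N^\ell(x)e^{\theta|x|}\le(1+\gamma)/2$ for large $\ell$, and the same sums for $b_j^\ell$, $j<N$, are bounded. Hence $\sum_{n,x}b_n^\ell(x)e^{\theta|x|}\le C$. The sum in (ii) is thus at most $C\ell^{-\beta m/N}$, and we choose $m\ge2\alpha sN/\beta$. For bounded $\ell$, (ii) follows from (i).
\end{proof}

Fix $\delta\in(0,1)$ such that $(\alpha-\delta)s\ge d+\delta$. Call a finite set $D$ {\it $\ell$-good} if
$$
\sum_{y,w\in D}|G^{D,\ell}(y,w)|\le\ell^{\alpha-\delta}
\quad\mbox{and}\quad
\sum_{y,w\in D,\,|y-w|\ge m\ell}|G^{D,\ell}(y,w)|\le\ell^{-\alpha-\delta}.
$$
This event depends only on the potential in $D$. By Lemma \ref{lm.frac} and Markov's inequality with power $s$,
\begin{equation}\label{bad}
\Prob\{D\mbox{ is not $\ell$-good}\}\le C|D|\ell^{-d-\delta}.
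\end{equation}

If $e\in\ell^1(\Z^d)$ satisfies $(H-z)e=0$ on $D$, then
\begin{equation}\label{rep}
e|_D=-G^{D,\ell}(f_1+f_2),
\end{equation}
where, for $y\in D$,
$$
f_1(y)=\sum_{|w-y|>\ell}J(y-w)e(w),\qquad
f_2(y)=\sum_{w\notin D,\,|w-y|\le\ell}J(y-w)e(w).
$$

\section{The $\ell^1$-norm of solutions}\label{ell1}

Let $S$ consist of one or two sites, and let $\mathcal E_S$ be the space of all $e\in\ell^2$ such that $(H-z)e=0$ outside $S$. It has a basis $u_y$, $y\in S$, where $u_y=\delta_y$ on $S$ and $u_y=-G^{S^c}J(\cdot-y)$ outside $S$. This basis does not depend on the potential in $S$. By Lemma \ref{lm.frac}(i), $\E|u_y(w)|^s\le C(1+|w-y|)^{-\alpha s}$. So
\begin{equation}\label{tight}
\E\Bigl(\sum_{|w-y|\ge n}|u_y(w)|\Bigr)^s\le C(1+n)^{d-\alpha s},\quad n\ge0.
\end{equation}
In particular, $\mathcal E_S\subset\ell^1$ almost surely. Put
$$
Z_S=\sup\{\|e\|_1:\ e\in\mathcal E_S,\ \|e\|_2=1\}.
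$$

\begin{Lemma}\label{lm.Z}
For every $k$, $\sup_{S,z}\E Z_S^k<\infty$.
\end{Lemma}

\begin{proof}
We first show that, on every scale, most of the $\ell^1$-mass of $e\in\mathcal E_S$ lies in exceptional cubes. For an integer $\ell$, tile $\Z^d$ by the cubes $\ell y+\{0,\ldots,\ell-1\}^d$. For such a cube $Q$, put $Q^+=\{y:\dist(y,Q)\le(m+1)\ell\}$. Call $Q$ {\it central} if $Q^+$ meets $S$, and {\it bad} if $Q^+$ is not $\ell$-good. There are at most $C$ central cubes. By (\ref{bad}), a cube is bad with probability at most $C\ell^{-\delta}$.

Suppose that $Q$ is neither central nor bad, and use (\ref{rep}) with $D=Q^+$. The function $f_2$ vanishes within distance $m\ell$ of $Q$. Also, if $y\in Q^+$ and $|w-y|>\ell$, then $\ell+\dist(w,Q)\le(m+3)|w-y|$. Hence
\begin{align*}
\sum_{y\in Q}|e(y)|&\le\ell^{\alpha-\delta}\|f_1\|_\infty+\ell^{-\alpha-\delta}\|f_2\|_\infty\\
&\le C\ell^{-\delta}\sum_w\bigl(1+\dist(w,Q)/\ell\bigr)^{-\alpha}|e(w)|.
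\end{align*}
Let $U_\ell$ be the union of the central and the bad cubes. Since $\alpha>d$, summation over $Q$ gives
\begin{equation}\label{mass}
\sum_{y\notin U_\ell}|e(y)|\le C\ell^{-\delta}\|e\|_1.
\end{equation}

Take a large integer $L$, and put $\ell_0=L$, $\ell_{j+1}=\ell_j\lfloor\ell_j^{\delta/(2d)}\rfloor$. Then $\ell_j^{1+\delta/(4d)}\le\ell_{j+1}\le\ell_j^2$. The tilings are nested, and a cube of level $j+1$ consists of at most $\ell_j^{\delta/2}$ cubes of level $j$, its children. Put $U=\bigcap_jU_{\ell_j}$. For large $L$, (\ref{mass}) implies $\sum_{y\notin U}|e(y)|\le\|e\|_1/2$. By the Cauchy--Schwarz inequality,
$$
Z_S\le2|U|^{1/2}.
$$

It remains to estimate $|U|$. We count bad cubes as in multiscale analysis \cite{DK}. Fix $K$, and choose $n$ such that $(1+\delta/(4d))^n\delta/2\ge K$. Outside an event of probability
$$
C\sum_{j\ge n}\ell_j^{\delta/2}\ell_j^{-\delta}\le CL^{-K},
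$$
no central cube of a level above $n$ has a bad child. Every site lies in a central cube on all sufficiently high levels. By downward induction, every site of $U$ then lies in a central cube of level $n$.

The central cubes of level $n$ contain at most $CnL^{2^nd}$ cubes of levels $1,\ldots,n$. There is a constant $C_0$ such that any $C_0r$ cubes of one level include $r$ cubes with disjoint sets $Q^+$, and these are bad independently. So a given cube has $C_0r$ or more bad children with probability at most $(CL^{-\delta/2})^r$. Choose $r$ with $r\delta/2\ge K+2^nd$. Outside a further event of probability $C_KL^{-K}$, the set $U$ is covered by at most $C(C_0r+C)^n$ cubes of side $L$.

Neither $n$ nor $r$ depends on $L$. Thus $\Prob\{Z_S>C_KL^{d/2}\}\le C_KL^{-K}$ for all large $L$. Since $K$ is arbitrary, the lemma follows.
\end{proof}

\section{One long hop; proof of Theorem \ref{th.bound}}\label{hop}

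Let $S=\{0,x\}$. Write $(e,e')=\sum_ye(y)e'(y)$, without conjugation. Define two matrices indexed by $y,w\in S$:
$$
B_{yw}=z\delta_{yw}-\sum_{v}J(y-v)u_w(v),\qquad W_{yw}=(\overline{u_y},u_w).
$$
They do not depend on $V_0$ or $V_x$. We have
$$
V_y\delta_{yw}-B_{yw}=((H-z)u_w)(y)=(u_y,(H-z)u_w)=(\overline{u_y},(H-z)u_w).
$$
It follows that $B$ is symmetric, that $\im B=\eta W$, and that
\begin{equation}\label{krein}
\bigl(G(y,w;z)\bigr)_{y,w\in S}=\bigl(\operatorname{diag}(V_0,V_x)-B\bigr)^{-1}.
\end{equation}
The normalized coupling mentioned in the Introduction is
$$
\tau=|B_{0x}|/\sqrt{\det W}.
$$
Since $u_0(0)=1$ and $u_x(0)=0$, the distance from $u_0$ to the line spanned by $u_x$ is at least one. Hence $\det W\ge\|u_x\|_2^2$ and $\tau\le\|J\|_2$.

\begin{Lemma}\label{lm.hop}
{\rm(i)} For every $k$, $\E\tau^k\le C_k|x|^{-\alpha k}$.

{\rm(ii)} As $|x|\to\infty$, uniformly in $z$,
$$
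|x|^\alpha B_{0x}+g(x/|x|)\sum_yu_0(y)\sum_wu_x(w)\to0\quad\mbox{in probability}.
$$
\end{Lemma}

\begin{proof}
For $e,e'\in\mathcal E_S$, consider the antisymmetric bilinear form
$$
\omega(e,e')=e'(0)\,((H-z)e)(0)-e(0)\,((H-z)e')(0).
$$
Then $\omega(u_0,u_x)=B_{0x}$. A change of basis multiplies $\omega$ by the determinant. Therefore $\tau=|\omega(e,e')|$ for every {\it orthonormal} basis $e,e'$ of $\mathcal E_S$. Moreover, if $\chi$ is the indicator of a ball that contains $0$ but not $x$, then
$$
\omega(e,e')=((H-z)e,\chi e')-(\chi e,(H-z)e')=(e,[H,\chi]e').
$$
We are free to choose the ball.

Fix an integer $r\ge1$. Let $|x|$ be so large that $\ell=|x|/(2(r+1)(m+1))\ge1$. For $j=1,\ldots,r$, put
$$
R_j=\frac{j|x|}{r+1},\qquad D_j=\bigl\{y:\ \bigl||y|-R_j\bigr|<(m+1)\ell\bigr\}.
$$
These annuli are disjoint and do not meet $S$. Suppose that $D=D_j$ is $\ell$-good, and let $\chi$ be the indicator of $\{|y|\le R_j\}$. We claim that
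\begin{equation}\label{onehop}
\Bigl|\omega(e,e')-\sum_{|y-w|>\ell}e(y)J(y-w)(\chi(w)-\chi(y))e'(w)\Bigr|
\le C\ell^{-\alpha-\delta}\|e\|_1\|e'\|_1.
\end{equation}

Indeed, a hop of length at most $\ell$ across the sphere has both ends in $D$. So the difference in (\ref{onehop}) equals $(e|_D,[H^{D,\ell},\chi]e'|_D)$. Write $e|_D=-G^{D,\ell}f$ and $e'|_D=-G^{D,\ell}f'$ as in (\ref{rep}). Since $G^{D,\ell}$ is symmetric, the difference equals
$$
\sum_{y,w\in D}f(y)(\chi(y)-\chi(w))G^{D,\ell}(y,w)f'(w).
$$
We have $\|f\|_\infty\le C\|e\|_1$, and likewise for $f'$. Thus the terms with $|y-w|\ge m\ell$ obey the bound in (\ref{onehop}). In the other non-zero terms, both $y$ and $w$ are at distance less than $m\ell$ from the sphere. There $f_2$ vanishes, so $|f(y)|\le C\ell^{-\alpha}\|e\|_1$ and $|f'(w)|\le C\ell^{-\alpha}\|e'\|_1$. These terms contribute at most $C\ell^{\alpha-\delta}\ell^{-2\alpha}\|e\|_1\|e'\|_1$. This proves (\ref{onehop}).

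For an orthonormal basis, (\ref{onehop}) gives $\tau\le C_r|x|^{-\alpha}Z_S^2$ as soon as one annulus is $\ell$-good. By (\ref{bad}) and independence, all $r$ annuli fail to be $\ell$-good with probability at most $C_r|x|^{-r\delta}$. Choose $r\ge\alpha k/\delta$. Then (i) follows from Lemma \ref{lm.Z} and the bound $\tau\le\|J\|_2$, which also covers bounded $|x|$.

For (ii), take $r=1$, $e=u_0$ and $e'=u_x$. The annulus is $\ell$-good with probability tending to one. After multiplication by $|x|^\alpha$, the kernel in (\ref{onehop}) is uniformly bounded. For any fixed $n$, it equals $-g(x/|x|)+o(1)$ on $\{|y|\le n,\ |w-x|\le n\}$. By (\ref{tight}), the remaining terms are small in probability when $n$ is large.
\end{proof}

Next we integrate over $V_0$ and $V_x$. Such two-site integrals go back to Minami \cite{Min}; we need the exact value.

\begin{Lemma}\label{lm.int}
We have
$$
\E|G(0,x;z)|^2=\pi^2\,\E\,\Theta\,h(\tau/\eta),\qquad
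\Theta=\int\rho(v)\rho(v')\,\mu(dv,dv'),
$$
where $\mu$ is a probability measure on $\R^2$ determined by $B$. Its second marginal is a Cauchy law. The scale of this law, and the distance from its centre to $\operatorname{Re}B_{xx}$, are at most $\eta\|u_x\|_2^2+|B_{0x}|\,\|u_x\|_2$. The same holds for the first marginal, with $0$ and $x$ interchanged.
\end{Lemma}

\begin{proof}
Put $\beta_1=\im B_{00}$, $\beta_2=\im B_{xx}$ and $B_{0x}=c=c_1+ic_2$. Put $\beta=\beta_1\beta_2-c_2^2=\eta^2\det W$. Let $v=V_0-\operatorname{Re}B_{00}$ and $v'=V_x-\operatorname{Re}B_{xx}$. By (\ref{krein}), $|G(0,x;z)|^2=|c|^2F(v,v')$, where
$$
F(v,v')=|(v-i\beta_1)(v'-i\beta_2)-c^2|^{-2}.
$$
The formula $\int|v-w|^{-2}dv=\pi/|\im w|$ gives
$$
\int F\,dv=\frac{\pi}{\beta_1(v'^2+\beta_2^2)+\im(c^2(v'+i\beta_2))}
=\frac{\pi/\beta_1}{(v'+c_1c_2/\beta_1)^2+\gamma^2},
$$
where $\beta_1^2\gamma^2=\beta(\beta_1\beta_2+c_1^2)=\beta(\beta+|c|^2)$. Hence
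$$
|c|^2\iint F\,dv\,dv'=\frac{\pi^2|c|^2}{\sqrt{\beta(\beta+|c|^2)}}=\pi^2h(\tau/\eta).
$$
Let $\mu$ have density proportional to $F$, in the original variables $V_0$, $V_x$. Both $\gamma$ and $|c_1c_2|/\beta_1$ are at most $\beta_2+|c|\sqrt{\beta_2/\beta_1}$. It remains to note that $\beta_1\ge\eta$ and $\beta_2=\eta\|u_x\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.bound}]
The function $h(\kappa)/\kappa$ increases and $h(\kappa)/\kappa^2$ decreases. Therefore
\begin{equation}\label{h}
\min(\lambda,\lambda^2)\le h(\lambda\kappa)/h(\kappa)\le\max(\lambda,\lambda^2).
\end{equation}
Apply this with $\lambda=|x|^\alpha\tau$ and $\kappa=|x|^{-\alpha}/\eta$. Since $\Theta\le\|\rho\|_\infty^2$, the theorem follows from Lemmas \ref{lm.int} and \ref{lm.hop}(i).
\end{proof}

\section{Real energies; proof of Theorem \ref{th.local}}\label{local}

We start by justifying the definitions made in the Introduction. Fix a real $E$, and let $D=\Z^d\setminus\{0\}$. If the spectral measure of $H^{D,\infty}$ at a site $y$ has mass $w$ at $E$, then $|G^D(y,y;E+i\eta)|\ge w/\eta$. By Lemma \ref{lm.frac}(i), almost surely $E$ is not an eigenvalue of $H^{D,\infty}$. So the solution $u$ is unique if it exists.

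Take $S=\{0\}$ and let $\eta\downarrow0$. By (\ref{tight}), the pairs $(V,u_0)$ are tight in $\R^{\Z^d}\times\ell^1$. Every limit in law $(V,u)$ satisfies $u(0)=1$ and $(H-E)u=0$ outside the origin. Thus $u=u(V)$ exists and is summable. By uniqueness, it is real and does not depend on $V_0$, and $(V,u_0)$ converges in law to $(V,u)$. By the spectral theorem, $u$ is also the $\ell^2$-limit of $u_0$, so it is jointly measurable in $E$ and $V$. Lemma \ref{lm.Z} and Fatou's lemma show that
\begin{equation}\label{zeta}
\sup_E\E\zeta^k<\infty\quad\mbox{for every }k.
\end{equation}

Next we show that, for almost every $E$, the density $\rho$ is almost surely continuous at $a=a(E)$. The function
$$
a(z)=z-(J,u_0)=z+(J,G^DJ)
$$
maps the upper half-plane into itself and has boundary values $a(E)$. For real $v$ and $\varepsilon>0$, the function $1/(v-i\varepsilon-a(z))$ is the Stieltjes transform of a probability measure. By Fatou's lemma,
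$$
\int\frac{\varepsilon\,dE}{(v-a(E))^2+\varepsilon^2}\le\pi.
$$
So the set $\{E:|a(E)-v|\le\varepsilon\}$ has measure at most $2\pi\varepsilon$, which is a weak form of Boole's equality. Hence preimages of null sets under $a$ are null, and the claim follows from Fubini's theorem. Call an energy with the claimed property {\it regular}.

\begin{proof}[Proof of Theorem \ref{th.local}]
Let $E$ be regular. Take sequences $|x_n|\to\infty$ and $\eta_n\downarrow0$, and put $\kappa_n=|x_n|^{-\alpha}/\eta_n$. Passing to a subsequence, we may assume that $x_n/|x_n|\to\theta$ and that $\kappa_n$ converges in $[0,\infty]$. Then the functions $\varphi_n(\lambda)=h(\lambda\kappa_n)/h(\kappa_n)$ converge locally uniformly to a continuous function $\varphi$.

Take $S=\{0,x_n\}$. In the product topology, $(V,V_{x_n+\cdot})$ converges in law to a pair $(V,V')$ of independent potentials. The tightness and uniqueness argument above shows that $(u_0,u_{x_n}(x_n+\cdot))$ converges in law in $\ell^1\times\ell^1$ to $(u(V),u(V'))$. By (\ref{tight}), $W_{0x_n}\to0$ in probability. Together with Lemma \ref{lm.hop}(ii), this gives the joint convergence in law
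$$
(B_{00},\,B_{x_nx_n},\,|x_n|^\alpha\tau)\ \Longrightarrow\ (a,\,a',\,|g(\theta)|\zeta\zeta').
$$
Also $B_{0x_n}\to0$ in probability. By Lemma \ref{lm.int}, the measure $\mu$ concentrates at $(B_{00},B_{x_nx_n})$. Since $E$ is regular, $\Theta$ converges in law to $\rho(a)\rho(a')$, jointly with the variables above.

By (\ref{h}) and Lemma \ref{lm.hop}(i) with $k=3$, the variables $\varphi_n(|x_n|^\alpha\tau)$ are uniformly integrable. Thus
$$
\frac{\E|G(0,x_n;E+i\eta_n)|^2}{\pi^2h(\kappa_n)}
=\E\,\Theta\,\varphi_n(|x_n|^\alpha\tau)
\to\E\,\rho(a)\rho(a')\varphi(|g(\theta)|\zeta\zeta').
$$
By (\ref{J}), (\ref{h}) and (\ref{zeta}), the main term in the theorem, divided by $\pi^2h(\kappa_n)$, has the same limit. As the original sequences were arbitrary, the proof is complete.
\end{proof}

Large energies play no part. The norm $\|f\|_1+\sup_x|x|^\alpha|f(x)|$ is submultiplicative under convolution, up to a constant factor, and the potential is bounded. So the Neumann series gives a constant $E_0>\|J\|_1+\max\{|v|:v\in\operatorname{supp}\rho\}$ such that
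\begin{equation}\label{large}
|G(0,0;z)|\le C|z|^{-1},\qquad|G(0,x;z)|\le C|z|^{-2}|x|^{-\alpha}
\end{equation}
for $|z|\ge E_0$ and $x\ne0$. If $|E|\ge E_0$, no value of $V_0$ in the support of $\rho$ makes $E$ an eigenvalue, so $\rho(a)=0$.

\begin{Lemma}\label{lm.sum}
$\int N_2(E)\,dE=1$. Consequently $0<A_q<\infty$ for every $q>0$.
\end{Lemma}

\begin{proof}
Put $\Phi(z)=\sum_yG(0,y;z)$. For a cube $\Lambda$, the spectral theorem gives $\frac\eta\pi\int\|G1_\Lambda\|_2^2\,dE=|\Lambda|$. Taking expectations and using stationarity, we get
$$
\frac\eta\pi\int\sum_{y,w}\frac{|\Lambda\cap(\Lambda+y-w)|}{|\Lambda|}\,
\E\,\overline{G(0,y;z)}\,G(0,w;z)\,dE=1.
$$
We have $\|G\delta_0\|_1\le Z_{\{0\}}/\eta$. So Lemma \ref{lm.Z} and (\ref{large}) allow us to let $\Lambda$ increase to $\Z^d$, which yields $\frac\eta\pi\int\E|\Phi|^2dE=1$.

With $S=\{0\}$, we have $G\delta_0=u_0/(V_0-a(z))$ and $\eta\|G\delta_0\|_2^2=\im G(0,0;z)$. Hence
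$$
\frac\eta\pi\,\E|\Phi|^2=\E\,\frac{|\sum_yu_0(y)|^2}{\|u_0\|_2^2}
\int\frac{\rho(v)}{\pi}\,\im\frac1{v-a(z)}\,dv.
$$
By Lemma \ref{lm.Z}, the right side is bounded and tends to $N_2(E)$ at every regular $E$ as $\eta\downarrow0$. By (\ref{large}), the energies $|E|\ge E_0$ contribute $O(\eta)$ to the integral. This proves the identity.

The function $N_q$ is bounded by (\ref{zeta}), has compact support, and is positive wherever $N_2$ is. This gives the second assertion.
\end{proof}

\section{Proof of Theorem \ref{th.moments}}\label{moments}

We first treat the Abel means. By Plancherel's theorem,
$$
\overline P_t(x)=\frac1{\pi t}\int\E|G(0,x;E+i/t)|^2dE.
$$
By (\ref{large}), the energies $|E|\ge E_0$ contribute at most $C\min(t,1/t)|x|^{-2\alpha}$. So Theorem \ref{th.bound} gives
\begin{equation}\label{Pbound}
\overline P_t(x)\le C\min(|x|^{-\alpha},\,t|x|^{-2\alpha})\quad\mbox{for all }t>0,\ x\ne0.
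\end{equation}
Define a finite measure $\nu$ on $[0,\infty)$ by
$$
\int f\,d\nu=\int\E\,\rho(a)\rho(a')f(\zeta\zeta')\,dE.
$$
Its moments are $\int\lambda^q\nu(d\lambda)=\int N_q^2\,dE\in(0,\infty)$. Theorems \ref{th.bound} and \ref{th.local} and dominated convergence give
\begin{equation}\label{Plocal}
t\,\overline P_t(x)=\pi\int h(t|J(x)|\lambda)\,\nu(d\lambda)+o\bigl(h(t|x|^{-\alpha})\bigr)
\quad\mbox{as }t,|x|\to\infty.
\end{equation}

Let $1<q<2$. Substitute $x=t^{1/\alpha}y$ in the sum defining $\overline M_p(t)$. The function $|y|^ph(|y|^{-\alpha})$ is integrable over $\R^d$. So, by (\ref{Pbound}) and (\ref{Plocal}),
\begin{align}
t^{1-q}\,\overline M_p(t)
&\to\pi\int_{\R^d}|y|^p\int h\bigl(|g(y/|y|)|\,|y|^{-\alpha}\lambda\bigr)\nu(d\lambda)\,dy\nonumber\\
&=\frac{\pi A_q}{\alpha}\int_0^\infty\frac{\kappa^{1-q}\,d\kappa}{\sqrt{1+\kappa^2}}
=\frac{\sqrt\pi A_q}{2\alpha}\,\Gamma\Bigl(1-\frac q2\Bigr)\Gamma\Bigl(\frac{q-1}2\Bigr).
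\label{abel}
\end{align}

Let $q=1$ and fix a large $n$. By (\ref{Pbound}), the sites outside the region $n\le|x|\le t^{1/\alpha}/n$ contribute $O(\log n)$ to $\overline M_p(t)$. Inside this region, (\ref{Plocal}) and the relation $h(\kappa)\sim\kappa$ at infinity give
$$
|x|^\alpha\,\overline P_t(x)=\pi|g(x/|x|)|\int N_1^2\,dE+o(1)\quad\mbox{as }n\to\infty,
$$
uniformly in $t$ and $x$. Summation over $x$ proves (ii).

Let $q\ge2$. By (\ref{Plocal}) and (\ref{h}), for large $t$ we have $\overline P_t(x)\ge ct|x|^{-2\alpha}$ with $c>0$, for all $|x|\ge t^{1/\alpha}$ in a cone where $g$ is bounded away from zero. Hence $\overline M_p(t)=\infty$.

It remains to remove the time average in (i). All operators below are covariant under translations. For such an operator $A$, let $\|A\|$ be the essential supremum of its norm, and put $\nn A^2=\E\|A\delta_0\|_2^2$. By stationarity $\nn{A^*}=\nn A$. Therefore $\nn{AA'}$ is bounded both by $\|A\|\,\nn{A'}$ and by $\nn A\,\|A'\|$, and $\nn{AA'}=\nn A$ if $A'$ is unitary.

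Let $\phi(y)=\int\widehat\phi(k)e^{ik\cdot y}dk$ be smooth with compact support. Denote by $\phi_R\circ A$ the operator with kernel $\phi((x-y)/R)A(x,y)$. Let $X$ be the position operator, and put $A_{(k)}=e^{ik\cdot X/R}Ae^{-ik\cdot X/R}$. Then
\begin{equation}\label{schur}
\phi_R\circ A=\int\widehat\phi(k)A_{(k)}\,dk,\qquad\|\phi_R\circ A\|\le\|\widehat\phi\|_1\|A\|.
\end{equation}
Fix a smooth $\psi:\R^d\to[0,1]$ equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Put
$$
U_t=e^{-itH},\qquad U_t^L=\psi_L\circ U_t,\qquad T(L,t)=\sum_{|x|>L}P_t(x).
$$
The kernel of $U_t^L$ vanishes at distances $2L$ or more. Also $\|U_t^L\|\le C$ and $\nn{U_t-U_t^L}^2\le T(L,t)$.

For $0\le u\le t$,
$$
U_t=U_u^LU_{t-u}^L+(U_u-U_u^L)U_{t-u}+U_u^L(U_{t-u}-U_{t-u}^L).
$$
The kernel of the first term vanishes at distances $4L$ or more. Hence $T(4L,t)\le C(T(L,u)+T(L,t-u))$. Averaging over $u\in[0,t]$ and using (\ref{Pbound}), we obtain
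\begin{equation}\label{tails}
T(L,t)\le C\min(L^{d-\alpha},\,tL^{d-2\alpha})\quad\mbox{for all }L\ge1,\ t>0.
\end{equation}
In particular, $M_p$ is bounded if $q<1$.

Now let $\phi$ be real, smooth, compactly supported and equal to zero for $|y|\le4c$, where $c>0$. Constants may now depend on $\phi$. Put
$$
Y_R(u)=R^{(\alpha-d)/2}\,\nn{\phi_R\circ U_{uR^\alpha}}.
$$
By (\ref{tails}), these functions are uniformly bounded for large $R$. We claim that, for $u,v\ge0$, $\varepsilon\in(0,c)$ and $R\ge1/\varepsilon$,
\begin{equation}\label{equi}
|Y_R(u+v)-Y_R(u)|\le C\bigl(\varepsilon+\sqrt{v\varepsilon^{d-2\alpha}}\bigr).
\end{equation}

To see this, put $t=uR^\alpha$, $t'=vR^\alpha$, $A=U_{t'}^{\varepsilon R}$ and $F=U_t-U_t^{cR}$. By (\ref{tails}),
$$
\nn F^2\le CR^{d-\alpha},\qquad\nn{U_{t'}-A}^2\le Cv\varepsilon^{d-2\alpha}R^{d-\alpha}.
$$
Applying (\ref{schur}) to the function $(e^{i\varepsilon k\cdot y}-1)\psi(y)$ on the scale $\varepsilon R$, we get $\|A_{(k)}-A\|\le C\varepsilon|k|$. The supports of the kernels give $\phi_R\circ(U_t^{cR}A)=0$ and $\phi_R\circ F=\phi_R\circ U_t$. Therefore
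\begin{align*}
\phi_R\circ U_{t+t'}-(\phi_R\circ U_t)U_{t'}
={}&\phi_R\circ\bigl(U_t(U_{t'}-A)\bigr)-(\phi_R\circ U_t)(U_{t'}-A)\\
&+\int\widehat\phi(k)F_{(k)}(A_{(k)}-A)\,dk.
\end{align*}
The first two terms on the right have norm $\nn\cdot$ at most $C\nn{U_{t'}-A}$. The third has norm at most $C\varepsilon\nn F$. This proves (\ref{equi}).

By (\ref{equi}), every sequence $R\to\infty$ has a subsequence along which $Y_R^2$ converges locally uniformly to a bounded continuous function. The Abel mean of $Y_R^2$ at $u>0$ equals
$$
R^{\alpha-d}\sum_x\phi(x/R)^2\,\overline P_{uR^\alpha}(x),
$$
which converges as $R\to\infty$, by (\ref{Plocal}). So all subsequential limits have the same Laplace transform, and they coincide. In particular, $Y_R(1)$ converges.

Let $1<q<2$ and $R=t^{1/\alpha}$. Take $\phi$ such that $\phi(y)^2\le|y|^p$, with equality for $\varepsilon\le|y|\le1/\varepsilon$. Summing (\ref{tails}) over dyadic shells, we get
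$$
0\le t^{1-q}M_p(t)-Y_R(1)^2\le C\bigl(\varepsilon^{\alpha(q-1)}+\varepsilon^{\alpha(2-q)}\bigr),
$$
where $C$ does not depend on $\phi$. Since $\varepsilon$ is arbitrary, $t^{1-q}M_p(t)$ converges to a finite limit $C_p$. By (\ref{tails}), $M_p$ is locally bounded, so $t^{1-q}\overline M_p(t)\to2^{1-q}\Gamma(q)C_p$. Compare this with (\ref{abel}), and use the duplication formula
$$
\Gamma(q/2)\,\Gamma((q+1)/2)=2^{1-q}\sqrt\pi\,\Gamma(q).
$$
This gives the constant in (i) and completes the proof of Theorem \ref{th.moments}.

\section{Application to the conductivity}\label{cond}

In the Kubo formula used by Aizenman and Graf \cite{AG}, the trace of the d.c.\ conductivity tensor at Fermi energy $E$ is the limit, as $\eta\downarrow0$, of
$$
K_\eta(E)=\frac{\eta^2}{\pi}\sum_x|x|^2\,\E|G(0,x;E+i\eta)|^2.
$$
We assume that $\sum_x|x|^2J(x)^2<\infty$, that is, $\alpha>d/2+1$.

\begin{Corollary}
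If $\alpha>\max(d,d/2+1)$, then $K_\eta(E)\to0$ as $\eta\downarrow0$, uniformly in $E$. If, in addition, $q=(d+2)/\alpha>1$, then, for almost every $E$,
$$
\eta^{q-2}K_\eta(E)\to\frac{\sqrt\pi}{2\alpha}\,
\Gamma\Bigl(1-\frac q2\Bigr)\Gamma\Bigl(\frac{q-1}2\Bigr)
N_q(E)^2\int_{\mathbb S}|g(\theta)|^qd\theta.
$$
\end{Corollary}

\begin{proof}
By Theorem \ref{th.bound},
$$
K_\eta(E)\le C\sum_{x\ne0}|x|^2\min(\eta|x|^{-\alpha},\,|x|^{-2\alpha}).
$$
The right side is $O(\eta^{2-q})$ if $1<q<2$, and $O(\eta\log(1/\eta))$ if $q\le1$. The limit follows from Theorem \ref{th.local} by the computation in (\ref{abel}), carried out at a fixed energy.
\end{proof}

Thus the fractional Anderson model with $d+4\sigma>2$ has zero d.c.\ conductivity at every energy throughout the regime (\ref{strong}). This settles, for the densities considered here, the question left open in \cite{DMR}.

\end{document}
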